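\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\title{\large\bf Deformed $W$-algebras ${\cal W}_{q,t}(\g,f)$ for all nilpotent orbits\\ of simply-laced Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\g$ be a simple Lie algebra of type $A$, $D$ or $E$, and let $f\in\g$ be any nilpotent element. We construct a two-parameter deformation of the affine $W$-algebra ${\cal W}^k(\g,f)$. Its generating currents are finite sums of vertex operators. They commute with screening currents attached to a positive braid and satisfy quadratic relations. We prove that they generate the algebra freely, and that the conformal limit is ${\cal W}^k(\g,f)$ at a formal generic level.
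\end{abstract}

\section{Introduction}

Quantum Drinfeld--Sokolov reduction attaches a vertex algebra ${\cal W}^k(\g,f)$ to each nilpotent element $f$ of a simple Lie algebra \cite{KW}. For principal $f$ there is a two-parameter deformation \cite{SKAO,FF,FR}, whose currents are sums of vertex operators commuting with screening currents. In simply-laced types these currents are the $qq$-characters of \cite{NKP}. Ding and Feigin \cite{DF} searched for further systems of this kind and found ${\cal W}_{q,t}(\mathfrak{sl}(2|1))$. Kojima \cite{Ko} obtained its quadratic relations.

A basic question is which $W$-algebras can be deformed in this way. Apart from the principal orbit and the zero orbit, where one has quantum affine algebras, the published constructions known to us concern special orbits. Negu\c{t} \cite{Ne} treated rectangular nilpotents in type $A$. Subregular nilpotents in type $A$ were treated in \cite{FJM,BBF}. Bershtein, Bourgine and Fursman \cite{BBF} name the extension to other orbits as a direction for future work. Those constructions use explicit formulae for the generators, which are not available for a general orbit of $E_8$.

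In this paper we answer the question for every nilpotent orbit in types $A$, $D$ and $E$. The main result is Theorem \ref{main}. The orbit determines a positive braid and a transversal slice in the group. We attach a boson to each letter of the braid, and take as screening currents the sums of vertex operators belonging to equal letters. The coordinates of the slice lift to finite currents commuting with them. We then identify the conformal limit indirectly: first the Poisson bracket, and then its quantization, which is unique up to the choice of level.

Several ideas come from earlier work. The screening sums are modelled on Feigin's homomorphism \cite{Be}. Mutations of vertex operators are studied in \cite{BBF}, and we realize them by an analogue of the quantum dilogarithm automorphism of \cite{FG}. Our Poisson algebra extends the difference Drinfeld--Sokolov reduction of \cite{FRS}, and we compute it with the two-forms of \cite{AMM}. Cohomological control of chiral quantizations is developed in \cite{BN}. Lemma \ref{coh} is known for Virasoro and affine algebras \cite{BDK}, and the Lie algebra in its proof is the wedge algebra of \cite{BW}.

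The paper is arranged as follows. Section 2 contains the definitions and the main theorem. In Section 3 we construct the currents and obtain the quadratic relations. In Section 4 we compute the classical and conformal limits. Section 5 gives examples and states what remains open.

\section{Preliminaries}

\subsection{Notation}

Let $G$ be the adjoint group of $\g$, with maximal torus $T$, Cartan subalgebra $\h$, maximal unipotent subgroup $U$ and opposite Borel subgroup $B_-$. Let $\alpha_i,e_i,f_i$ $(1\le i\le r)$ be the simple roots and Chevalley generators, with $(e_i,f_i)=1$. We put $x_i(p)=\exp(pe_i)$, and let $\dot s_i$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ under the $i$-th homomorphism $SL_2\to G$. The character $\chi_i:U\to\C$ is defined by $\chi_i(x_j(p))=\delta_{ij}p$. Vertex algebras over complete rings are understood topologically.

Include $f$ in an $\mathfrak{sl}_2$-triple with raising element $e$. Let $v_1,\dots,v_n$ be homogeneous coordinates of $v\in\g^e$, with conformal weights $d_j\ge1$. Put $R=\C[\partial^sv_j]$ and $\nabla=\partial+\ad(f+v)$. For $\theta$ with values in $\g^f=(\g^e)^*$, there is a unique $\xi\in\theta+[e,\g]$ with $\nabla\xi\in\g^e$. The formula
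\begin{equation}\label{DS}
H\theta=\nabla\xi
\end{equation}
defines the Hamiltonian operator of the classical $W$-algebra \cite{DKV}. The entry $H_{ij}$ has weight $d_i+d_j-1$.

Put $\hbar=1/k$. After rescaling the affine currents by $\hbar$, the algebra ${\cal W}^k(\g,f)$ is freely generated over $\C[[\hbar]]$ by fields $W_j$ of weight $d_j$ \cite{KW,DK}. They satisfy
\begin{equation}\label{Wrel}
[W_i{}_\lambda W_j]=\hbar\,Q_{ij}(\hbar;\lambda,W),
\end{equation}
where $Q_{ij}$ is a normally ordered polynomial. At $\hbar=0$ it is the $\lambda$-bracket of $H$.

\subsection{Slices}

A word $(i_1,\dots,i_\ell)$ in the letters $1,\dots,r$ defines a positive braid $\beta$ and a Weyl group element $w$. Let $T_w$ be the identity component of the fixed subgroup of $w$ in $T$, with Lie algebra $\h^w$. Set
\[
B_i(p)=x_i(p)\dot s_i,\qquad \Sigma=\C^\ell\times T_w,\qquad A(p,h)=B_{i_1}(p_1)\cdots B_{i_\ell}(p_\ell)\,h .
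\]
We call the word \emph{adapted} to $f$ if the following two conditions hold.
\begin{itemize}
\item[(A1)] A power of $\beta$ is divisible by the full twist $\Delta^2$.
\item[(A2)] For some $\sigma_0\in\Sigma$ the element $A(\sigma_0)$ is conjugate to $\exp f$, and $dA$ maps $T_{\sigma_0}\Sigma$ isomorphically onto a complement to the tangent space of this conjugacy class.
\end{itemize}

\begin{thm}[Duan \cite{Du}]\label{duan}
Every nilpotent element has an adapted word.
\end{thm}
One takes a good position braid representative of the Weyl group class that Lusztig's map $\Psi$ assigns to $\exp f$. Such a braid is a good element, which gives (A1), and (A2) is the transversality statement of \cite[Theorem 1.2]{Du}. The choice of the lift of $w$ is immaterial, since $T=T_w\cdot(1-w)T$. Earlier versions of these slices are in \cite{HL}.

Fix an adapted word. Put $N=\ell+1$, add a \emph{torus letter} $i_N=0$, and extend by $i_{b+N}=i_b$ to all $b\in\Z$. For $i_a\neq0$, let $a^+$ be the next position with the same letter. For $i_b=i\ne0$ we set
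\[
B_b=B_i(p_b),\qquad M_b=M_i(y_b):=x_i(y_b)\dot s_ix_i(y_b^{-1})\in B_-,\qquad \Lambda_b=\alpha_i^\vee(y_b).
\]
For $i_b=0$ we set $B_b=M_b=\Lambda_b=h_b\in T$. In both cases $\Lambda_b$ is the torus part of $M_b$. The \emph{Miura map} is defined by
\begin{equation}\label{miura}
n_{b-1}M_b=B_bn_b,\qquad n_b\in U .
\end{equation}
Given $n_{b-1}$ and $M_b$, this determines $B_b$ and $n_b$. For $i_b=i\ne0$ it gives
\begin{equation}\label{pb}
p_b=y_b+\chi_i(n_{b-1}),\qquad \chi_i(n_b)=y_b^{-1}.
\end{equation}

For adjacent $i,j$, multiplication in $SL_3$ gives $M_i(y_1)M_j(y_2)M_i(y_3)=M_j(y_1')M_i(y_2')M_j(y_3')$, where
\begin{equation}\label{clbraid}
y_1'=y_3+y_2/y_1,\qquad y_2'=y_1y_3,\qquad y_3'=y_2/y_1'.
\end{equation}
The $B_i(p)$ satisfy the braid relation with a polynomial change of parameters. So a braid move does not change the $n_b$ outside it. After a reduced word of the longest element $w_0$, the value of $n_b$ is independent of the initial value, by uniqueness of the decomposition $U\dot w_0U$. Hence, by (A1), each $n_b$ and $p_b$ is a well-defined Laurent polynomial in finitely many $y_c$, $h_c$ with $c\le b$.

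\subsection{Free fields and screening currents}

We now regard $y_b(z)$ and $h_b^\lambda(z)$, for $\lambda$ in the root lattice, as symbols of vertex operators. We impose $y_{b+N}(z)=y_b(qz)$ and $h_{b+N}(z)=h_b(qz)$. Products of symbols are normally ordered. The monomials in symbols at the points $q^it^jz$ form a free $\Z[q^{\pm1},t^{\pm1}]$-module ${\cal Y}$, where $q$ and $t$ shift the argument. Restricting $h$ to $T_w$ gives a quotient ${\cal Y}_w$. Define
\begin{equation}\label{X}
X_a(z)=y_a(z/t)\,y_{a^+}(tz)\prod_{a<b<a^+}\Lambda_b(z)^{\alpha_{i_a}} .
\end{equation}

Let the bar invert $q$ and $t$. A \emph{form} is a pairing $K(m,m')$ of monomials, linear in $m'$, with $K(m',m)=-\overline{K(m,m')}$. It defines a Heisenberg algebra and vertex operators by
\[
[m_{[s]},m'_{[s']}]=\delta_{s+s',0}\frac{t^s-t^{-s}}{s}K(m,m')(q^s,t^s),\qquad m(z)=\;:\exp\sum_{s\in\Z}m_{[s]}z^{-s}:\,.
\]
For $s=0$ we take the limit, and zero modes are ordered symmetrically. If $K(m,m')=\sum c_{ij}q^it^j$, the contraction is
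\[
\langle m(z_1),m'(z_2)\rangle=\prod_{i,j}\varphi(q^it^jz_2/z_1)^{c_{ij}},\qquad \varphi(x)=\frac{x-t}{tx-1}=\varphi(1/x)^{-1}.
\]
We call a form \emph{admissible} if
\begin{equation}\label{adm}
K(y_b,X_a)=\sum_sq^s(\delta_{b+sN,a}-\delta_{b+sN,a^+}),\qquad K(h^\lambda,X_a)=0 .
\end{equation}

We also need a classical form. Let $\tau$ be the shift $z\mapsto qz$. Put $\h_b=\C\alpha^\vee_{i_b}$ for $i_b\neq0$, and $\h_b=\h^w$ for $i_b=0$. For a local functional $F$, consider the following linear system for $\zeta_b\in\h$ with $\zeta_{b+N}=\tau\zeta_b$:
\begin{equation}\label{cartan}
\delta_F\log\Lambda_b:=\zeta_b-\zeta_{b-1}\in\h_b,\qquad \tfrac12(\zeta_{b-1}+\zeta_b,\,\cdot\,)|_{\h_b}=\frac{\delta F}{\delta\log\Lambda_b}.
\end{equation}

\begin{lem}\label{forms}
{\rm(i)} There is an admissible form $K_0$ on ${\cal Y}$ whose values are Laurent polynomials.

{\rm(ii)} There is an admissible form $K$ on ${\cal Y}_w$, with values in $\mathbf Q(q,t)$ regular at $q=t=1$, such that the solution of \eqref{cartan} is
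\[
\delta_F\log m'=-\sum_mK(m,m')(\tau,1)\,\frac{\delta F}{\delta\log m},
\]
where $m$ runs over a basis of symbols.
\end{lem}
{\it Proof.} By \eqref{adm}, the coefficient of $q^0$ in $K(X_a,X_c)$ is $t-t^{-1}$ for $c=a$, $t^{-1}$ for $c=a^+$, and $-t$ for $a=c^+$. For adjacent letters it is $-1$ if $a<c<a^+<c^+$, and $1$ if $c<a<c^+<a^+$. Otherwise it is zero. So \eqref{adm} is skew on the span of the $X_a$.

For $1\le a\le\ell$, we can solve \eqref{X} for $y_{a^+}$ if $a^+<N$, and for $h_N^{\alpha_{i_a}}$ otherwise. Thus these $X_a$, together with the first $y_b$ of each letter, form a basis of ${\cal Y}$. Declaring the latter symbols orthogonal gives $K_0$.

At $\tau=1$, the homogeneous system \eqref{cartan} gives $\zeta_b=s_{i_b}\zeta_{b-1}$ for $1\le b\le\ell$, and $(1-w^{-1})\zeta_0\in\h^w$. Hence $\zeta_0\in\h^w$, and the equation at the torus letter gives $\zeta_0=0$. So \eqref{cartan} has a unique solution regular at $\tau=1$. It defines a form $K^{\rm cl}(q)$, which is skew by summation by parts.

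Whenever $\zeta_b-\zeta_{b-1}=\delta\log\Lambda_b$, we have at $t=1$
\begin{equation}\label{rho}
\delta\log X_a=\rho_{a^+}-\rho_a,\qquad \rho_b=\tfrac12\alpha_{i_b}(\zeta_{b-1}+\zeta_b).
\end{equation}
Hence $K^{\rm cl}$ satisfies \eqref{adm} at $t=1$.

Suppose that a variation at $q=t=1$ kills all $X_a$. By \eqref{rho}, we can subtract a constant from $\zeta$ so that all $\rho_b$ vanish. Then $\zeta$ is periodic and is determined by $\zeta_0\in\h^w$. So $X_1,\dots,X_\ell$ are independent in ${\cal Y}_w$ at $q=t=1$. Complete them by symbols to a basis over the local ring at this point, and define $K$ on those symbols by $K^{\rm cl}$. $\Box$

\medskip
We fix such forms $K_0$ and $K$. The \emph{screening currents} are the sums $\mathsf S_i(z)=\sum_{i_b=i}S_b(z)$ for $1\le i\le r$. The symbols $S_b$ obey
\[
S_a(z)/S_{a^+}(z)=X_a(z),\qquad K(y_a,S_b)=\sum_sq^s\delta_{a+sN,b},\qquad K(h^\lambda,S_b)=0 .
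\]

A \emph{finite current} is a finite linear combination, with coefficients rational in $q,t$, of products of the symbols $y_b^{\pm1},h_b^\lambda$ and of derivatives of their logarithms, taken at points $t^jz$. Here the derivative is $\partial=z\,d/dz$. Let ${\cal W}_{q,t}(\g,f)$ be the space of finite currents $F$ on ${\cal Y}_w$ such that, for all $i$,
\begin{equation}\label{scr}
\mathsf S_i(z_1)F(z_2)\ \text{ has no pole at }z_1\in t^{\Z}z_2 .
\end{equation}
Only finitely many $S_b$ contribute to these poles. When $S_{b+N}(z)=S_b(qz)$, condition \eqref{scr} says that $F$ commutes with the sum over one period up to a total difference, as required in \cite{DF}.

\subsection{Main theorem}

Put $q=e^\ep$, $t=e^\eta$ and $\eta=\kappa\ep$. We expand currents first in $\eta$ and then in $\ep$. Let ${\cal A}$ be the differential algebra generated by the symbols of one period and their inverses. We have
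\begin{equation}\label{green}
\log\langle m(z),m'(e^xz)\rangle=K(m,m')(e^{\ep\partial_x},e^{\eta\partial_x})\log\varphi(e^x),
\end{equation}
where $\log\varphi(e^x)=-\eta\coth(x/2)+O(\eta^3)$. This is symmetric in the two fields. So the Wick rule makes ${\cal A}[[\kappa,\ep]]$ a vertex algebra in the variable $x$, commutative modulo $\kappa$.

\begin{thm}\label{main}
Let $\g$ be simply-laced and let $f$ be any nilpotent element. There are currents $P_a(z)\in{\cal W}_{q,t}(\g,f)$, for $i_a\neq0$, with $P_{a+N}(z)=P_a(qz)$ and the following properties.

{\rm(1)} At $t=1$ we have $P_a=p_a$. The limits at $t=1$ of elements of ${\cal W}_{q,t}(\g,f)$ are exactly the differential polynomials in the $p_b$ and $h_b^\lambda$.

{\rm(2)} With $f_{a,b}(z_2/z_1)=\langle y_a(z_1),y_b(z_2)\rangle^{-1}$, the quadratic relations
\begin{align*}
&f_{a,b}\Big(\frac{z_2}{z_1}\Big)P_a(z_1)P_b(z_2)-f_{b,a}\Big(\frac{z_1}{z_2}\Big)P_b(z_2)P_a(z_1)\\
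&\qquad=\sum_{\gamma\in q^\Z t^\Z}\ \sum_{s\ge0}\partial_1^s\delta\Big(\frac{\gamma z_2}{z_1}\Big)R_{a,b}^{\gamma,s}(z_2)
\end{align*}
hold, where $\delta(z)=\sum_{j\in\Z}z^j$. The sum is finite and $R_{a,b}^{\gamma,s}\in{\cal W}_{q,t}(\g,f)$.

{\rm(3)} The currents $P_1,\dots,P_\ell$ and $h^\lambda$ have expansions in ${\cal A}[[\kappa,\ep]]$. They freely generate a vertex subalgebra ${\cal V}$, in the sense of Proposition \ref{pbw}. There are a series $1/k=-2\kappa+O(\kappa^2)$ in $\C[[\kappa,\ep^{1/2}]]$ and an embedding of vertex algebras
\[
\iota:{\cal V}\longrightarrow{\cal W}^k(\g,f)\,\widehat\otimes\,\C[[\kappa,\ep^{1/2}]] .
\]
We have $\iota(P_a)=\sum_{m\ge0}\ep^mP_a^{(m)}$, where $P_a^{(m)}$ has conformal weight at most $m$, and likewise for $h^\lambda$. For every generator $W_j$ there is $F_j\in{\cal V}[\ep^{1/2}]$ with
\[
W_j=\lim_{\ep\to0}\ep^{-d_j}\iota(F_j).
\]
\end{thm}

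Part (3) says that the conformal limit of ${\cal W}_{q,t}(\g,f)$ is ${\cal W}^k(\g,f)$.

\section{Currents and quadratic relations}

\subsection{The lattice algebra}

In this section we work with ${\cal Y}$ and $K_0$. Adjoin one $S_b$ of each letter as a new symbol, and declare these symbols orthogonal. Write $K_0=K^\circ+K_++K_-$, where the three parts contain the zeroth, positive and negative powers of $q$.

The \emph{lattice algebra} has the symbols at all positions $b\in\Z$ as independent generators, and has the form $K^\circ$. Taylor expansion in $\eta$ is injective on finite currents. The Wick rule gives a vertex algebra of power series in $\eta$ whose coefficients are differential Laurent polynomials. Modulo any power of $\eta$ its products are bidifferential operators, so they extend to localizations and completions. Let ${\cal K}$ be the algebra obtained by inverting all nonzero polynomials in the undifferentiated symbols.

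Let ${\cal W}^\circ$ consist of the series $F$ in the symbols $y,h$, with Laurent coefficients, such that $\mathsf S_{i\,(s)}F=0$ for all $i$ and all $s\ge0$. This is a vertex subalgebra, and $\eta F\in{\cal W}^\circ$ implies $F\in{\cal W}^\circ$. Modulo $\eta$, the operator $\eta^{-1}\mathsf S_{i\,(s)}$ is a nonzero multiple of the derivation of jets given by
\begin{equation}\label{clscr}
\delta\log y_b(x)=\delta_{i,i_b}\,x^sS_b(x).
\end{equation}

\begin{lem}\label{cl}
A differential Laurent polynomial in $y,h$ that is killed by the derivations \eqref{clscr} is a differential polynomial in the $p_b$ and $h_b^\lambda$. The same holds if $h$ is restricted to $T_w$.
\end{lem}
{\it Proof.} Let the polynomial involve only positions $c<b\le c'$. Regard $n_c$ as a free variable, and put $Z=U\times\{(p_b,h_b)_{c<b\le c'}\}$. The recursion \eqref{miura} defines nonzero $y_b$ on the open set $Z^\circ$ where all $n_c^{-1}B_{c+1}\cdots B_b$ lie in $B_-U$. This set meets every fibre of the projection to $(p,h)$, because $B_-U$ is dense in $G$.

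Keep $(p,h)$ fixed and put $\delta n_c=\vartheta_cn_ce_i$. Then \eqref{miura} gives
\[
\delta n_b=\vartheta_bn_be_i,\qquad \vartheta_b=\vartheta_{b-1}\Lambda_b^{-\alpha_i},\qquad \delta\log y_b=-\delta_{i,i_b}\vartheta_{b-1}/y_b .
\]
The ratio of the last expressions at $a$ and $a^+$ is $X_a$. So these vector fields and their jets are the derivations \eqref{clscr}, up to an invertible factor for each $i$. Since the $e_i$ generate ${\rm Lie}\,U$, the polynomial is constant along the fibres of the jet space of $Z^\circ$. It therefore descends to a regular function of the jets of $(p,h)$. $\Box$

\subsection{Mutations}

We now restrict to finitely many positions. The algebra is graded by the lattice of exponents of the symbols. For an injective real linear function $\theta$ on this lattice, consider the series $\sum F_u$ that have finitely many terms in each half-space $\theta(u)>-M$. Every rational function has such an expansion.

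Let ${\cal C}$ be the set of $F\in{\cal K}$ with the following property. For every such $\theta$, the expansion of $F$ satisfies this finiteness condition uniformly in $\eta$, and each $F_u$ is the expansion of a finite current over $\mathbf Q(t)$.

We also filter all our algebras by \emph{degree}, with
\[
\deg\partial=1,\qquad \deg\eta=\deg\ep=-1,
\]
and with $\kappa$ and the symbols of degree $0$. By \eqref{green}, $\deg F_{(s)}F'\le\deg F+\deg F'-s-1$.

\begin{lem}\label{mut}
Let $X$ be a monomial with $K^\circ(X,X)=t-t^{-1}$, and assume that $K^\circ(\,\cdot\,,X)$ takes the value $1$. There is an automorphism $\mu_X$ of ${\cal K}$ that preserves ${\cal C}$ and the degree, and satisfies
\begin{align*}
\mu_X\big(m(z)\big)&=m(z)&&\text{if }K^\circ(m,X)=0,\\
\mu_X\big(m(z)\big)&=m(z)+m(z)X(z/t)^{-1}&&\text{if }K^\circ(m,X)=-1,\\
\mu_X\big(m(z)+m(z)X(tz)^{-1}\big)&=m(z)&&\text{if }K^\circ(m,X)=1.
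\end{align*}
The denominators of $\mu_X(F)$ are products of $1+X$ and of classical images of denominators of $F$.
\end{lem}
{\it Proof.} First let $\theta(X)>0$. Let $D_s$ be the zero mode of $\prod_{j=0}^{s-1}X(t^{2j}z)^{-1}$, acting by the sum of residues. It is a derivation divisible by $\eta$, and it preserves finite currents. Therefore
\[
\mu_X=\exp\Big(\sum_{s\ge1}\frac{(-1)^sD_s}{s(t^s-t^{-s})}\Big)
\]
is an automorphism of the $\theta$-completion. It preserves the degree and the finiteness conditions for this $\theta$.

The first formula is clear. For $K^\circ(m,X)=-1$, put $m_j=m(z)\prod_{l=1}^jX(t^{1-2l}z)^{-1}$. Then $K^\circ(m_j,X)=-t^{2j}$. The contraction of $m_j$ with the integrand of $D_s$ telescopes:
\[
\prod_{l=0}^{s-1}\varphi(t^{2j+2l}x)=t^s\,\frac{1-t^{2j-1}x}{1-t^{2j+2s-1}x}.
\]
Its residue gives $D_sm_j=-(t^s-t^{-s})m_{j+s}$. So $\mu_X$ acts on the $m_j$ as $\exp\log(1+E)=1+E$, where $Em_j=m_{j+1}$. For $K^\circ(m,X)=1$, use $m_j=m(z)\prod_{l=1}^jX(t^{2l-1}z)^{-1}$. The residue has the opposite sign, and $\mu_X$ acts as $(1+E)^{-1}$. This proves the three formulae.

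The monomials with $K^\circ(m,X)\in\{0,-1\}$ generate all monomials. Every element of ${\cal K}$ is a convergent sum of solutions $F$ of equations $Q_{(-1)}F=Q'$, where $Q,Q'$ are normally ordered polynomials in these generators. Such an equation is solved uniquely, order by order in $\eta$, by dividing by the classical limit of $Q$. Hence $\mu_X$ preserves ${\cal K}$, has the stated denominators, and is determined on ${\cal K}$ by the first two formulae. In particular it is independent of $\theta$. By the third formula, $\mu_X^{-1}$ also preserves ${\cal K}$.

It remains to check the finiteness conditions when $\theta(X)<0$. In additive notation put ${\sf T}(m)=m-t^{-1}K^\circ(X,m)X$. This map is invertible, and it preserves $K^\circ$ because $K^\circ(X,X)=t-t^{-1}$. So it is a monomial automorphism of ${\cal K}$ that preserves ${\cal C}$. The third formula for $X^{-1}$ shows that $\mu_X=\mu_{X^{-1}}^{-1}\circ{\sf T}$ on the generators, and hence on ${\cal K}$. Now apply the first part of the proof to $X^{-1}$. $\Box$

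\medskip
A \emph{seed} for a word without torus letters is a family of monomials $y_b,S_b$ such that $K^\circ(y_b,S_c)=\delta_{bc}$ and $S_c/S_{c^+}=X_c$, with $X_c$ given by \eqref{X}.

\begin{lem}\label{braid}
Suppose that the positions $1,2,3$ of a seed carry the letters $i,j,i$, with $i,j$ adjacent. Put $X=X_1=y_1(z/t)y_3(tz)/y_2(z)$ and
\begin{align*}
y_1'&=y_3(tz),& y_2'&=y_1(z)y_3(z),& y_3'&=y_2(z)/y_3(tz),\\
S_1'&=S_2(z)X(tz)^{-1},& S_2'&=S_1(z),& S_3'&=S_2(z).
\end{align*}
With the other monomials unchanged, this is a seed for the word with $j,i,j$ at these positions. We have $\mu_X(\mathsf S_l')=\mathsf S_l$ for all $l$, and modulo $\eta$ the elements $\mu_X(y_b')$ are given by \eqref{clbraid}.
\end{lem}
{\it Proof.} The pairings follow from $S_1'=S_2(z)S_3(tz)/S_1(tz)$. Let $a$ and $c$ be the last positions before $1$ with letters $i$ and $j$ respectively. The new ratios of screening symbols are
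\[
X_a'=X_a,\quad X_c'=X_c(z)X(tz),\quad X_1'=X(tz)^{-1},\quad X_2'=X_1X_3,\quad X_3'=X_2 .
\]
Substitution shows that each agrees with \eqref{X} for the new word. The relations for other letters are unchanged, since $y_2'=y_1y_3$ and $y_1'y_3'=y_2$.

The pairings of $S_1(z/t)$, $S_2$ and $y_3$ with $X$ are $-1$, $1$ and $-1$. The pairings of $y_1y_3$, $y_2$, the remaining $y_b$ and the $S_b$ with $b\neq 1,2,3$ are zero. Lemma \ref{mut} now gives $\mu_X(S_2')=S_1+S_3$, $\mu_X(S_1'+S_3')=S_2$, and the classical formulae. $\Box$

\begin{prop}\label{cur}
For each $a$ with $i_a\ne0$, there is a finite current $P_a^\circ$ whose expansion lies in ${\cal W}^\circ$, has degree at most $0$, and reduces to $p_a$ modulo $\eta$. It is $y_a(z)$ times an expression in the $X_c^{\pm1}$ and their derivatives.
\end{prop}
{\it Proof.} Going backwards from $a$, multiply the $y_b$ with $b<a$ by monomials in $h$, so that \eqref{X} holds without torus letters whenever its positions are at most $a$. This gives a seed for the word up to $a$ with the torus letters deleted. Classically, a $T$-valued gauge transformation of \eqref{miura} removes the torus letters and preserves the $X_c$ and $p_a/y_a$. So we may assume that there are no torus letters.

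By (A1), braid and commutation moves at positions before $a$ bring the letter $i_a$ to position $a-1$. In the resulting seed consider
\[
P'=y_a(z)+y'_{a-1}(z/t^2)^{-1}.
\]
Its product with $S'_{a-1}(z_1)+S_a(z_1)$ has two simple poles at $z_1=z/t$. Their residues cancel, because $S'_{a-1}/S_a=y'_{a-1}(z/t)y_a(tz)$. So $P'$ commutes with all $\mathsf S_i'$.

Apply the automorphisms of Lemma \ref{braid} to $P'$, and call the result $P_a^\circ$. It lies in ${\cal C}$, commutes with all $\mathsf S_i$, and has the stated form and degree. By \eqref{pb} and \eqref{clbraid}, its classical limit is $p_a$.

We show that its coefficients are Laurent polynomials. They are regular wherever the classical variables $y'_b$ of all intermediate words are finite and nonzero. Braid moves act polynomially on $p$. Hence, as in Lemma \ref{cl}, this open set meets every fibre of $Z^\circ$.

Suppose that the coefficient of $\eta^M$ is the first one that is not Laurent. Let it have a pole along an irreducible hypersurface $g=0$ in the torus. The order $\eta^{M+1}$ of $\mathsf S_{i\,(0)}P_a^\circ=0$ shows that each derivation \eqref{clscr} with $s=0$ sends this coefficient to a Laurent polynomial. Comparing orders of poles, we see that these vector fields are tangent to $g=0$. The preimage of the hypersurface in $Z^\circ$ is therefore a union of fibres. It then meets the open set above, which is a contradiction.

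Thus the expansion of $P_a^\circ$ is the same for $\theta$ and $-\theta$. Since $P_a^\circ\in{\cal C}$, only finitely many graded components are nonzero. So $P_a^\circ$ is a finite current. $\Box$

\medskip
We choose these currents for $1\le a\le\ell$ and define the others by translation. By Lemma \ref{cl},
\begin{equation}\label{flat}
{\cal W}^\circ/\eta{\cal W}^\circ=\C[\partial^sp_b,\ \partial^sh_b^\lambda].
\end{equation}

\subsection{Proof of Theorem \ref{main} (1) and (2)}

For a product $m$ of symbols at arbitrary points, put $\nu(m)=\langle m,m\rangle_+\,m$, where the contraction is taken with $K_+$. Extend $\nu$ to derivatives by differentiation. Since
\[
\langle m,m'\rangle_+\langle m',m\rangle_+=\langle m,m'\rangle_+\langle m,m'\rangle_-,
\]
the map $\nu$ carries lattice products to products for $K_0$. It preserves finite currents, is the identity modulo $\eta$, and does not raise the degree.

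From \eqref{X} we get
\[
K_0(S_a,S_a)-K_0(S_{a^+},S_{a^+})=K_0(X_a,S_a)+K_0(S_{a^+},X_a)=0 .
\]
Hence $K_0(S_b,S_b)=0$ and $\nu(S_b)=S_b$ for all $b$. For a finite current, the vanishing of all the modes $\mathsf S_{i\,(s)}$ is equivalent to the absence of poles at points of $t^\Z$. So $\nu(P_a^\circ)$ satisfies \eqref{scr}. We define $P_a$ as its restriction to $T_w$.

Take two finite lattice currents, and sum the residues of $F(z_1)F'(z_2)\,dz_1/(z_1-z_2)$ over $z_1\in t^\Z z_2$. The result is a finite current whose classical limit is the product of the limits of $F$ and $F'$. Applying $\nu$, we see that every differential polynomial in $p,h$ is a limit of an element of ${\cal W}_{q,t}(\g,f)$. The converse is Lemma \ref{cl}. This proves (1).

By Proposition \ref{cur} and \eqref{adm}, the two products on the left of (2) are expansions of one rational function. Its poles lie at $z_1/z_2\in q^\Z t^\Z$, so the difference has the stated form. For generic $z_1,z_2$, the product has no singularity with $\mathsf S_i$ at the points of $t^\Z z_1\cup t^\Z z_2$, because neither factor has one. This property is expressed by contour integrals, so it passes to the Laurent coefficients at $z_1\in t^\Z z_2$. The other poles are reduced to this case by $P_{a+N}(z)=P_a(qz)$. This proves (2). $\Box$

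\section{Conformal limit}

\subsection{Expansion at $q=t=1$}

Let ${\cal P}$ be the algebra of functions on the jets of $\Sigma$. Choose a monomial basis of ${\cal P}$. Lift it to ordered normally ordered products of the $P_a$, the $h^\lambda$ and their derivatives. We call these lifts \emph{PBW monomials}.

\begin{prop}\label{pbw}
The PBW monomials form a topological basis of ${\cal V}$ over $\C[[\kappa,\ep]]$, compatible with the degree filtration.
\end{prop}
{\it Proof.} The generators have degree at most $0$, so their expansions contain no negative powers of $\ep$.

At $\ep=0$, the Miura map $(y,h)\mapsto(p,h)$ of periodic sequences is dominant, both for $h\in T$ and for $h\in T_w$. Indeed, all letters occur, so $M_1\cdots M_N$ is generically regular semisimple. A preimage of $(p,h)$ is determined by $n_0$, and hence by the Borel subgroup $n_0B_-n_0^{-1}$, which contains $A(p,h)$. So the map is generically finite between varieties of equal dimension.

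Therefore the PBW monomials are independent modulo $(\kappa,\ep)$, and their leading terms have the expected degrees. It remains to show that their closed span is a subalgebra. By this independence, we may invert $\ep$ for the purpose.

First let $h\in T$ and use $K_0$. Let $\Phi$ be $\nu$ followed by expansion in $\ep$. Let $E$ be the closed span of $\Phi({\cal W}^\circ)$ over $\C((\ep))[[\kappa]]$. Modulo a power of $\eta$, the contractions in a product of two elements of $\Phi({\cal W}^\circ)$ are rational in $e^x$, with finitely many poles $x=j\ep$. Near each pole the product is the image of a lattice product $Y^\circ$. Hence
\begin{equation}\label{res}
\Phi(F)_{(s)}\Phi(F')=\sum_j\mathop{\rm Res}_{x=j\ep}\ x^s\,\Phi\big(Y^\circ(\tau^jF,x-j\ep)F'\big),
\end{equation}
where $\tau$ translates positions by $N$.

So $E$ is a subalgebra. Singular lattice products lie in $\eta{\cal W}^\circ$. Therefore \eqref{res} lies in $\kappa E$ for $s\ge0$, and it is congruent to $\Phi(F_{(-1)}F')$ modulo $\kappa E$ for $s=-1$. Let $E'\subset E$ be the closed span of the PBW monomials. By \eqref{flat} and $\Phi(P^\circ_{a+N})=e^{\ep\partial}\Phi(P^\circ_a)$, we obtain $\Phi({\cal W}^\circ)\subset E'+\kappa E$. Induction on the order in $\kappa$ gives $E=E'$.

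Now replace $K_0$ by the pullback of $K$ to ${\cal Y}$. The two forms agree whenever one argument is some $X_c$. By Proposition \ref{cur}, a product of generators at points $x_1,\dots,x_M$ changes only by an invertible scalar function. The generated subalgebra is the closed span of the coefficients of such products, so it is still $E$. Modulo $\kappa$ the PBW monomials are unchanged, so they are still a basis.

Finally, restriction to $T_w$ is a homomorphism for the form $K$. It maps $E$ onto the subalgebra generated by the restricted currents. Modulo $\kappa$ times this subalgebra, the PBW monomials for $T_w$ span it. They are independent, so they form a basis. $\Box$

\subsection{Classical limit}

By \eqref{green} and Lemma \ref{forms}, the Poisson bracket of ${\cal V}/\kappa{\cal V}={\cal P}[[\ep]]$ has Hamiltonian flows $-2\ep\,\delta_F$, with $\delta_F$ given by \eqref{cartan}. Put $D=\ep\partial$, so that $\tau=e^D$. Let $u_1,\dots,u_n$ be coordinates on $\Sigma$ vanishing at $\sigma_0$. Let $\widehat R$ be the ring of formal series in the $D^su_j$, complete for the total number of factors $u$ and $D$.

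\begin{prop}\label{poisson}
There are formal coordinates $J_1,\dots,J_n$ of $\widehat R$, and a matrix $\mathsf B$ of power series in $D$ with coefficients in $\widehat R$, such that
\[
\delta_FJ=(1+H\mathsf B)^{-1}H\,\frac{\delta F}{\delta J}.
\]
Here $H$ is the operator \eqref{DS} with $(v,\partial)$ replaced by $(J,D)$.
\end{prop}
{\it Proof.} Consider links $L_b\in G$ with $L_{b+N}=\tau L_b$. A \emph{framing} of a variation $\delta$ is a sequence $\xi_b\in\g$ with $\xi_{b+N}=\tau\xi_b$ and $\delta L_b=L_b\xi_b-\xi_{b-1}L_b$. For a second variation $\delta'$ put
\[
\omega_L(\xi,\delta')=\int\sum_{b=1}^N\tfrac12\big(\xi_{b-1}+\Ad_{L_b}\xi_b,\ \delta'L_b\,L_b^{-1}\big).
\]
A gauge transformation depending on the fields acts by $\tilde L_b=g_{b-1}^{-1}L_bg_b$ and $\tilde\xi_b=\Ad_{g_b^{-1}}\xi_b+g_b^{-1}\delta g_b$. Put
\[
l=\delta L_bL_b^{-1},\qquad c_1=\delta g_{b-1}g_{b-1}^{-1},\qquad c_2=\Ad_{L_b}(\delta g_bg_b^{-1}),
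\]
and use primes for $\delta'$. Substitution gives
\begin{equation}\label{gauge}
\omega_{\tilde L}(\tilde\xi,\delta')-\omega_L(\xi,\delta')=\int\sum_b\tfrac12\big[(c_1+c_2,\,l'+c_2'-c_1')-(l,\,c_1'+c_2')\big].
\end{equation}
We have dropped the telescoping differences of $(\xi_b,\delta'g_bg_b^{-1})$. The right side depends only on $\delta$ and $\delta'$, and not on the framing.

\emph{Step 1.} For the links $B_b$, consider the linear equations saying that $\xi$ frames a variation $\delta$ of $(p,h)$ and that $\omega_B(\xi,\delta')=\delta'F$ for all $\delta'$. This is a square system in $(\delta,\xi)$.

At $\ep=0$ and at $\sigma_0$, a solution of the homogeneous system moves $A$ along its conjugacy class. So $\delta=0$ by (A2). Then $\xi_0$ commutes with $A$ and is orthogonal to the image of $dA$, so $\xi_0=0$ by (A2) again. Thus the system has a unique solution after we invert a function on $\Sigma$ that is nonzero at $\sigma_0$. By dominance, this function can also be inverted in the Miura variables.

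\emph{Step 2.} We show that this solution is $\delta_F$. Let $\tilde\xi_b$ be the ${\rm Lie}\,B_-$ component of $\Ad_{n_b^{-1}}\xi_b$. Put $n_b^{-1}\delta n_b=\tilde\xi_b-\Ad_{n_b^{-1}}\xi_b$. Then $\tilde\xi$ frames a variation of $M_b=n_{b-1}^{-1}B_bn_b$ that is tangent to both $B_-$ and $U\dot s_iU$. These meet transversally along the curve $M_i(y)$; at a torus letter replace $U\dot s_iU$ by $T_wU$. So we have lifted $\delta$ to the Miura variables.

For this gauge transformation, \eqref{gauge} vanishes. At a torus letter all the pairings are zero. At a letter $i$, we have $l,c_1\in{\rm Lie}\,U$, and the $e_i$-component of $l-c_1$ is $\delta y_b$. The element $c_2$ lies in $\Ad_{B_b}{\rm Lie}\,U$, and it pairs with ${\rm Lie}\,U$ only through its $f_i$-component $-\delta(y_b^{-1})$. The summand is
\[
\tfrac12\big[\delta y_b\,\delta'(y_b^{-1})-\delta(y_b^{-1})\,\delta'y_b\big]=0 .
\]
Hence $\omega_M(\tilde\xi,\delta')=\delta'F$. Only the Cartan components $\zeta_b$ of $\tilde\xi_b$ enter this equation, and it is exactly \eqref{cartan}. So $\delta=\delta_F$.

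\emph{Step 3.} For $J\in\g^e$, define the holonomy by $e^{D+f+J}={\rm Hol}(J)\,e^D$. We solve
\[
g^{-1}A\;\tau(g)={\rm Hol}(J),\qquad g\in G(\widehat R),\quad J\in\g^e\otimes\widehat R,
\]
by successive approximation, starting from $J=0$ and an element conjugating $A(\sigma_0)$ to $\exp f$. This is possible because the linearization
\[
(\xi,J)\mapsto\frac{e^{\ad f}-1}{\ad f}\big([f,\xi]+J\big)
\]
is a bijection from $[e,\g]\oplus\g^e$ to $\g$. By (A2), the linear part of $u\mapsto J$ is invertible. So the $J_j$ are formal coordinates.

Apply the gauge transformation $g_b=(B_1\cdots B_b)^{-1}g$ for $0\le b<N$. It turns the links into $1,\dots,1,{\rm Hol}(J)$. Write $\xi$ for the new framing at position $0$, and put $\nabla=D+\ad(f+J)$. This operator is topologically nilpotent and skew-adjoint. We have
\[
\Ad_{\rm Hol}\circ\tau=e^\nabla,\qquad \delta{\rm Hol}\cdot{\rm Hol}^{-1}=\frac{e^\nabla-1}{\nabla}\,\delta J .
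\]
The framing equation therefore becomes $\delta J=\nabla\xi$, and
\[
\omega(\xi,\delta')=\int\Big(\xi,\frac{\sinh\nabla}{\nabla}\delta'J\Big)=\int(\xi,\delta'J)-\int\Big(\delta J,\frac{\sinh\nabla-\nabla}{\nabla^2}\delta'J\Big).
\]
The last term and \eqref{gauge} are bilinear in the jets of $\delta J$ and $\delta'J$, with coefficients in $\widehat R$. Let $\theta$ be the $\g^f$-component of $\xi$. Integration by parts gives $\delta F/\delta J=\theta+\mathsf B\,\delta J$. By \eqref{DS}, $\delta J=H\theta$. The formula follows. $\Box$

\medskip
Now substitute $J_j=\ep^{d_j}v_j$. The entries of $\mathsf B$ have weight at least $0$, and $H_{ij}$ has weight $d_i+d_j-1\ge1$. So the series $(1+H\mathsf B)^{-1}H$ converges, and each factor $\mathsf BH$ raises the order in $\ep$. In the variables $v_j$ the Poisson bracket is
\begin{equation}\label{limit}
-2\Big(H+\sum_{m>0}\ep^mH^{(m)}\Big),
\end{equation}
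where $H^{(m)}_{ij}$ has weight $d_i+d_j-1+m$.

\subsection{Rigidity}

Let $C=R\otimes\bigwedge[\partial^s\theta_j]$, graded by the number of odd variables $\theta$. It carries the Poisson differential $d$, with $dv=H\theta$. The variational Poisson complex of $H$ is $C/\partial C$ \cite{DK,BDK}. Its $1$-cochains are infinitesimal changes of generators, and its $2$-cochains are skew $\lambda$-brackets.

\begin{lem}\label{coh}
The second cohomology of $C/\partial C$ is one-dimensional and is spanned by $H$.
\end{lem}
{\it Proof.} Let $\xi\in\g\otimes C^1$ be as in \eqref{DS}, so that $dv=\nabla\xi$. From $d^2v=0$ we get $\nabla(d\xi+\frac12[\xi,\xi])=0$. Comparing highest derivatives shows that $\nabla$ is injective on $\g\otimes C^2$. Hence $d\xi=-\frac12[\xi,\xi]$.

At $v=0$, a formal series $\theta(x)$ determines the pair $(\xi(0),\nabla\xi)\in\g\oplus\g^e[[x]]$. This correspondence is bijective, since a linear differential equation has a unique solution with given initial value. So, modulo $v$, the components of $\xi$ and the $\partial^s(dv_j)$ form a basis of the span of the $\partial^s\theta_j$.

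Give $\theta_j$ the weight $1-d_j$. These weights are bounded below, and those of the $v_j$ are positive. By graded Nakayama, $C$ is freely generated by the $\partial^sv_j$, the $d(\partial^sv_j)$ and the components of $\xi$. Thus $C$ is the tensor product of a contractible algebra and the Chevalley--Eilenberg complex of $\g$. In particular $H^2(C)=0$ and $H^3(C)=\C$.

The map $\partial$ is injective in positive degrees. By the long exact sequence, $H^2(C/\partial C)$ injects into $H^3(C)$. The cochain $H$ has density $(\xi,\nabla\xi)$, and
\[
d(\xi,\nabla\xi)=-\tfrac12([\xi,\xi],\nabla\xi)=-\tfrac16\,\partial([\xi,\xi],\xi).
\]
So $H$ maps to a nonzero multiple of the Cartan $3$-cocycle. $\Box$

\subsection{Proof of Theorem \ref{main} (3)}

Identify ${\cal V}$ with ${\cal P}[[\kappa,\ep]]$ by Proposition \ref{pbw}. By the Wick formula, its products modulo $\kappa^M$ are bidifferential operators of bounded order, with coefficients in ${\cal P}[[\ep]]$; compare \cite{AKM}.

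The substitution $u=u(J)$, $J_j=\ep^{d_j}v_j$ embeds ${\cal P}[[\ep]]$ in $R[[\ep^{1/2}]]$. The image becomes dense in $R((\ep^{1/2}))$ after we adjoin $\ep^{\pm1/2}$. By the chain rule, the partial derivatives in the $\partial^su_j$ extend continuously. Hence the products extend to a vertex algebra structure on
\[
{\cal B}=R((\ep^{1/2}))[[\kappa]].
\]
It is filtered by degree, with $\deg v_j=d_j$, and its Poisson bracket is \eqref{limit}.

We construct $W_j\in{\cal B}$ of degree at most $d_j$, and $\hbar\in\C[[\kappa,\ep^{1/2}]]$, satisfying \eqref{Wrel}. Start with $W_j=v_j$ and $\hbar=-2\kappa$. Call a $2$-cochain of \emph{excess} $m$ if its entries have weight $d_i+d_j-1+m$, and a $1$-cochain of excess $m$ if its entries have weight $d_j+m$. The differential preserves the excess. By Lemma \ref{coh}, every $2$-cocycle of nonzero excess is exact.

By the Jacobi identity, the lowest nonzero $H^{(m)}$ in \eqref{limit} is a cocycle. Its excess is $m>0$, so a change $W_j\mapsto W_j+\ep^m\psi_j$, with $\psi_j$ of weight $d_j+m$, removes it. These changes converge. We may therefore assume that \eqref{Wrel} holds modulo $\kappa^2$.

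Suppose that the difference of the two sides of \eqref{Wrel} is $\kappa^{M+1}c$ modulo $\kappa^{M+2}$, where $M\ge1$. Expand the Jacobi identity for three generators by the Wick formula, both in ${\cal B}$ and in ${\cal W}^k(\g,f)$. The two expansions agree up to order $\kappa^{M+1}$. At order $\kappa^{M+2}$, they differ by the terms in which one bracket is $c$ and the other is the Poisson bracket. The sum of these terms is a nonzero multiple of $dc$. Both identities hold, so $dc=0$.

Write $c=\sum_m\ep^mc_m$. By the degree filtration, all components of $c_m$ have excess at most $m$. Lemma \ref{coh} gives
\[
c_m=d\psi_m+\gamma_mH,
\]
where $\psi_m$ has excess at most $m$, and $\gamma_m=0$ for $m<0$. Adding a suitable multiple of $\kappa^M\sum\ep^m\psi_m$ to $W$ removes the first term. Adding $\kappa^{M+1}\sum\gamma_m\ep^m$ to $\hbar$ removes the second. The degree bounds are kept, and the corrections converge in $\kappa$. We obtain \eqref{Wrel} with $\hbar=-2\kappa+O(\kappa^2)$.

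Modulo $\kappa$ we have $W_j=v_j+O(\ep^{1/2})$. So the ordered monomials in the $W_j$ and their derivatives form a topological basis of ${\cal B}$, compatible with the degree. Thus ${\cal B}$ is the completed scalar extension of ${\cal W}^k(\g,f)$, and we take $\iota$ to be the inclusion of ${\cal V}$. The generators $P_a$ and $h^\lambda$ have degree at most $0$, which gives their stated expansions.

Conversely, $\ep^{d_j}W_j$ has degree at most $0$. Each of its coefficients in $\kappa$ is therefore a power series in $\ep^{1/2}$ and the $D^su_i$. Truncate these series and lift them by PBW monomials, order by order in $\kappa$. This gives $F_j\in{\cal V}[\ep^{1/2}]$ with $\iota(F_j)=\ep^{d_j}W_j+O(\ep^{d_j+1/2})$. $\Box$

\section{Conclusion and Discussion}

We have constructed a deformation of ${\cal W}^k(\g,f)$ for every nilpotent element of a simply-laced Lie algebra. It has $\dim\g^f$ free generators, each a finite sum of vertex operators and their derivatives.

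For a Coxeter word, the $X_a$ are the root currents of \cite{FR} with parameters $q$ and $t^2$, up to conventions. For $\g=\mathfrak{sl}(2)$ and the word $(1)$, we recover the deformed Virasoro algebra:
\[
P(z)\propto y(z)+y(z/qt^2)^{-1},\qquad K(y,y)=\frac{1-q}{t^{-1}+qt}.
\]
The word $(1,1)$ gives two currents with two terms each, together with a torus current, and their conformal limit is the affine $\mathfrak{sl}(2)$ algebra. For the distinguished orbit $E_8(a_7)$, the fifth power of a bipartite Coxeter word gives forty currents in forty bosons.

Three points remain open. First, we have obtained the level as a formal series and computed only its leading term. The principal case suggests $k+h^\vee=-1/(2\kappa)$, but we have not proved this, and we make no claim about special numerical levels. Second, the currents $R_{a,b}^{\gamma,s}$ are given by a finite procedure and not by closed formulae like those of \cite{Ko}. Third, we have not treated non-simply-laced algebras or superalgebras. For the former, one needs analogues of Lemma \ref{braid} in types $B_2$ and $G_2$. The arguments of Sections 4.2 and 4.3 do not depend on the type in an essential way.

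\end{document}
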